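\documentclass{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate,booktabs}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\sG}{\mathsf G}
\newcommand{\sE}{\mathsf E}
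\newcommand{\sM}{\mathsf M}
\newcommand{\sH}{\mathsf H}
\newcommand{\sB}{\mathsf B}
\newcommand{\sX}{\mathsf X}

\begin{document}

\title{Hydrodynamic limit beyond shocks for lattice gases with arbitrarily slowly diverging stirring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the scalar conservation law $\partial_t\rho+\dv f(\rho)=0$, for all times, from non-attractive lattice gases in several space dimensions. The dynamics is any finite range exchange process that preserves the Bernoulli measures, combined with nearest neighbour stirring. In dimension $d\ge3$ the density converges to the Kruzhkov solution whenever the relative intensity of the stirring tends to infinity, however slowly, while the macroscopic viscosity vanishes. In dimension two it is enough that the intensity grows faster than $(\log N)^8$, where $N$ is the size of the system. The flux need not be convex or genuinely non-linear. We also obtain local equilibrium and convergence of the specific entropy. As a consequence, for $d\geq 3$ the Euler scale behaviour at a fixed small asymmetry is close to the Kruzhkov solution.
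\end{abstract}

\section{Introduction}

This paper is about the derivation of entropy solutions $\rho:[0,\infty)\times\T^d\to[0,1]$ of
\begin{equation}\label{cl}
\partial_t\rho+\dv f(\rho)=0,\qquad \rho(0,\cdot)=\rho_0,
\end{equation}
from a lattice gas on $\Lambda_N=(\Z/N\Z)^d$ with generator
\begin{equation}\label{gen}
L=S+\eps A,
\end{equation}
observed at times $tN/\eps$. Here $\T^d=(\R/\Z)^d$, $S$ is nearest neighbour stirring, and $A$ is an asymmetric exchange dynamics with mean current $f$. Equivalently, one runs $A$ on the Euler time scale $N$ and adds stirring of intensity $1/\eps$. This intensity is known as the \emph{artificial} or \emph{microscopic viscosity}. The macroscopic viscosity is $1/(\eps N)$.

While the solution of \eqref{cl} is smooth, Yau's relative entropy method \cite{Yau91} applies. Once shocks have formed, one needs an entropy inequality for every convex function of the density, although the particle system has only one natural entropy. For attractive systems a coupling supplies the missing inequalities \cite{Rez91,BGRS06}. The general non-attractive case is a long-standing problem, see the recent account in \cite{Set26}.

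The known approach to non-attractive systems in the presence of shocks is the stochastic compensated compactness of Fritz \cite{Fri04}, developed further in \cite{FT04,FN06}. It has two limitations. It is confined to one space dimension, and it needs a large artificial viscosity: in our notation, the condition in \cite{FT04} is $1/\eps\gg N^{1/2}$. In several dimensions the weakly asymmetric regime $\eps\sim1/N$ is well understood \cite{KOV89,BFG13}, but there the limit equation is viscous and has no shocks. We are not aware of a published derivation of \eqref{cl} beyond shocks from a general non-attractive lattice gas in dimension $d\ge2$, even for $\eps=N^{-a}$. Here we give such a derivation, and for $d\ge3$ we impose no growth rate at all on the artificial viscosity.

We now describe the model. Configurations are $\eta\in\{0,1\}^{\Lambda_N}$. We write $\tau_x$ for the shift and $\eta^{x,y}$ for the configuration with the values at $x$ and $y$ exchanged. Given finitely many non-negative local functions $c_y$, $y\in\Z^d$, independent of $N$, set
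\begin{align*}
SF(\eta)&=\sum_x\sum_{i=1}^d\big[F(\eta^{x,x+e_i})-F(\eta)\big],\\
AF(\eta)&=\sum_{x}\sum_yc_y(\tau_x\eta)\big[F(\eta^{x,x+y})-F(\eta)\big].
\end{align*}
For a local function $h$, let $\bar h(\rho)$ be its mean under the Bernoulli product measure of density $\rho$. This is a polynomial in $\rho$. The flux is
\[
f=\sum_y y\;\overline{c_y\,(\eta(0)-\eta(y))}.
\]
Let $\nu$ be the uniform measure on configurations, and let $\eta^n(x)$ be the average of $\eta$ over $x+\{0,\dots,n-1\}^d$. We denote by $(\eta_t)$ the process generated by \eqref{gen}.

\begin{assumption}\label{ass}
Let $d\ge2$ and $\eps=\eps_N$.
\begin{enumerate}[(a)]
\item The measure $\nu$ is invariant for $A$, for all large $N$.
\item We have $\eps\to0$ and $\eps N\to\infty$. If $d=2$, then also $\eps(\log N)^8\to0$.
\item There are a measurable $\rho_0:\T^d\to[0,1]$ and integers $n_N\ge1$ with $\eps n_N\to0$ such that
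\[
\E\int_{\T^d}\big|\eta_0^{n_N}(\lfloor Nx\rfloor)-\rho_0(x)\big|\dd x\to0 .
\]
\end{enumerate}
\end{assumption}

Condition (c) allows deterministic initial data. It also holds for the \emph{product measure with profile $\rho_0$}, whose marginals are the averages of $\rho_0$ over the cells of side $1/N$.

Let $\rho\in C([0,\infty);L^1(\T^d))$ be the Kruzhkov solution of \eqref{cl}, see \cite{Kru70} and Theorem \ref{thm:diperna} below. Our first result is the hydrodynamic limit, together with local equilibrium.

\begin{theorem}\label{thm:main}
Let Assumption \ref{ass} hold and let $T>0$. For every $\varphi\in C(\T^d)$,
\begin{equation}\label{hl}
\E\sup_{t\le T}\Big|N^{-d}\sum_x\varphi(x/N)\,\eta_{tN/\eps}(x)-\int_{\T^d}\varphi\,\rho(t,\cdot)\Big|\to0 .
\end{equation}
For every local function $h$ and every $\varphi\in C([0,T]\times\T^d)$,
\begin{equation}\label{le}
\E\Big|\int_0^TN^{-d}\sum_x\varphi(t,x/N)\,h(\tau_x\eta_{tN/\eps})\dd t-\int_0^T\!\!\int_{\T^d}\varphi\,\bar h(\rho)\Big|\to0 .
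\end{equation}
\end{theorem}

Our second result says that the particle system loses exactly as much entropy as the Kruzhkov solution. Let $g_t$ be the density of the law of $\eta_t$ with respect to $\nu$, and set
\[
H(g)=\nu[g\log g],\qquad s(\rho)=\rho\log(2\rho)+(1-\rho)\log(2-2\rho).
\]

\begin{theorem}\label{thm:entropy}
Under Assumption \ref{ass}, for every $t>0$,
\[
N^{-d}H(g_{tN/\eps})\to\int_{\T^d}s(\rho(t,x))\dd x .
\]
\end{theorem}

Since $\eps_N$ may tend to zero at any rate when $d\ge3$, we can also take the limit $N\to\infty$ first, with the jump rates held fixed.

\begin{corollary}[fixed asymmetry]\label{cor:fixed}
Let $d\ge3$, assume \textup{(a)}, and start from the product measure with profile $\rho_0$. Let $\mathrm{Err}(N,\eps)$ be the left hand side of \eqref{hl} or of \eqref{le}. Then
\[
\lim_{\eps\to0}\limsup_{N\to\infty}\mathrm{Err}(N,\eps)=0 .
\]
\end{corollary}

\begin{proof}
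Otherwise $\mathrm{Err}(N_k,\eps_k)$ stays away from zero for some $\eps_k\to0$ and some increasing $N_k\ge k/\eps_k$. This contradicts Theorem \ref{thm:main}.
\end{proof}

\begin{remark}[examples]
Every polynomial $f:[0,1]\to\R^d$ with $f(0)=f(1)=0$ occurs. Fix $k\ge1$ and $e\in\{\pm e_i\}$. Let a particle jump from $x$ to an empty site $x+e$ at rate
\[
\sum_{m=0}^{k-1}\ \prod_{l\in\{-m,\dots,k-m\}\setminus\{0,1\}}\eta(x+le).
\]
The total rates into and out of any configuration agree, because their difference telescopes, first within each window of $k+1$ sites and then over the windows. So (a) holds. The flux is $k\rho^k(1-\rho)e$, and we can take positive combinations of these generators. Already for $k=2$, the process \eqref{gen} is not attractive for any $\eps>0$: an isolated particle at $x$ leaves faster when a particle is added at $x+2e$.
\end{remark}

\begin{remark}[what is not covered]
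We do not identify the limit at fixed $\eps$, and we do not treat $d=1$. In $d=2$ we do not know whether the logarithmic condition is needed, and we have not optimised its exponent. It comes from a sum over scales that converges only for $d\ge3$, in line with the superdiffusivity of driven lattice gases in low dimensions \cite{LQSY04}.
\end{remark}

\subsection{Organisation of the article}

Section \ref{sec:strategy} explains the argument informally, and Section \ref{sec:setup} collects notation and the results that we quote. In Section \ref{sec:small} we prove a static estimate for fluctuations on small scales, Proposition \ref{prop:LT}. Section \ref{sec:entropy} is the core of the paper. There we construct a random reference profile, show that it satisfies approximate entropy inequalities, and deduce Theorem \ref{thm:main}. Section \ref{sec:layer} deals with the initial layer and with Theorem \ref{thm:entropy}. Appendix \ref{app:FK} contains a Feynman--Kac bound, and Appendix \ref{app:index} lists the main symbols.

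\section{Strategy of the proof}\label{sec:strategy}

This section is informal and is not used later. Let $j$ be the microscopic current of $A$. If $u$ is a coarse-grained version of $\eta$, then the balance law for an entropy $\Phi(u)$ contains the error
\begin{equation}\label{heur}
\eps\sum_x\Phi''(u)\,\nabla u\cdot\big(j-f(u)-f'(u)z\big),\qquad z=\eta-u .
\end{equation}
Its time integral must be $o(N^d)$, and the total entropy dissipation at our disposal is $O(N^d)$.

Suppose that $u$ is a block average at a single scale $\ell$. To resolve shocks, whose width is of order $1/\eps$, we need $\ell\ll1/\eps$. To make the thermal noise negligible over a time $N/\eps$, we need $\ell$ to be at least a power of $N$. These two demands force a polynomially large artificial viscosity. But a small scale is needed only where the profile is steep. We therefore let the scale depend on the point and on the profile, roughly as $\ell(x)^{-2}\sim|\nabla u(x)|$. The proof has four steps.

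\begin{enumerate}
\item[1.] \emph{Below the local scale}, fluctuations are controlled by the Dirichlet form. What is left of \eqref{heur} is a quadratic form $\la z,K(u)z\ra$ in the averages of $z$ over cubes of side $\ell(x)$. The trace of $K(u)$ measures the noise, and it obeys a bound of Lieb--Thirring type, $\tr K(u)\lesssim\sum_x|\nabla u|^{1+d/2}$. For $d\ge2$ and bounded gradients this is controlled by the dissipation $\sum_x|\nabla u|^2$.

\item[2.] \emph{Above the local scale}, we force $u$ to follow $\eta$. We define $u$ by a viscous conservation law with the feedback $K(u)z$. This term has a good sign in the relative entropy, and it absorbs the remainder from Step 1.

\item[3.] The profile is now random and correlated with $\eta$. We add noise to the feedback. By Girsanov's theorem, the pair $(\eta,u)$ is then close in relative entropy to an independent pair, so weights built from $u$ can be treated as if they were deterministic.

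\item[4.] The relative entropy computation shows that the feedback and $\nabla z$ are small in a suitable sense. We then study $\Phi(u)+\Phi'(u)z$. In its evolution the feedback always comes multiplied by $z$, which gives the entropy inequality for every convex $\Phi$.
\end{enumerate}

Several ingredients have precedents. Step 1 is a form of the second order Boltzmann--Gibbs principle \cite{GJ14,JM18}. It is proved by a multiscale use of the logarithmic Sobolev inequality, as in \cite{EMY94,QY98}, on a partition of the kind used for Lieb--Thirring inequalities in \cite{LS13}. Relative entropy with respect to a profile that reacts to the solution appears in the method of shifts \cite{Leg11}, and feedback through local averages is the nudging of data assimilation \cite{AOT14}. Step 3 is in the spirit of the second law with feedback control \cite{SU10}.

\section{Setup}\label{sec:setup}

Throughout, $N$ is large, and $C$ and $\lesssim$ involve constants independent of $N$. For functions on $\Lambda_N$ we set $\nabla_iu(x)=u(x+e_i)-u(x)$, $\dv=-\nabla^*$ and $\Delta=\dv\nabla$. Vector fields are functions of the bonds $b=(x,i)$. A function of sites that multiplies a vector field is evaluated at $x$, and $|\nabla u|(x)$ is the Euclidean norm over $i$. The symbols $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to $\ell^2$ with counting measure. We write $[u]_B$ for the average of $u$ over a set $B$, and $\hat u$ for the point of $[0,1]$ closest to $u$.

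Routing each jump along a fixed lattice path gives local functions $j_i$ with $\bar j_i=f_i$ and
\begin{equation}\label{cons}
L\eta=\Delta\eta-\eps\dv j,\qquad j(x,i)=j_i(\tau_x\eta).
\end{equation}
We extend $f$ from $[0,1]$ to a smooth, compactly supported function on $\R$.

The process $M_t=\eta_t-\int_0^tL\eta_s\dd s$ is a martingale. The predictable quadratic variation of $\la\phi,M\ra$ grows at rate at most $C\|\nabla\phi\|^2$. Duhamel's formula reads
\begin{equation}\label{duhamel}
\eta_t=e^{\tau\Delta}\eta_{t-\tau}-\eps\int_{t-\tau}^te^{(t-s)\Delta}\dv j_s\dd s+\int_{t-\tau}^te^{(t-s)\Delta}\dd M_s .
\end{equation}
We shall use the standard fact that the kernel of $\nabla^ke^{t\Delta}$ has $\ell^1$ norm at most $C(1+t)^{-k/2}$, for $k=1,2$.

For a probability density $g$ with respect to $\nu$ and a cube $B$, let
\[
I_B(g)=2\sum_{b\subset B}\nu\Big[\big(\sqrt{g(\eta^b)}-\sqrt{g(\eta)}\big)^2\Big],
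\]
where $\eta^b$ is the exchange across $b$. Let $I(g)$ be the same sum over all bonds. For functions $Y,Y'$ of $\eta$ we write
\[
Y\preceq aI_B+Y'\quad\text{if}\quad \nu[gY]\le aI_B(g)+\nu[gY']\ \text{ for every density }g,
\]
and likewise with $I$ or with sums of several $I_B$. Such relations can be added and chained.

Let $B$ be a cube of side $r$, and let $m_B=[\eta]_B$. Let $E_B$ be the conditional expectation under $\nu$ given $m_B$ and the configuration outside $B$. The logarithmic Sobolev inequality for stirring \cite{Yau97,LY98} holds uniformly in the number of particles. It states that
\begin{equation}\label{lsi}
\nu\big[g\log(g/E_Bg)\big]\le C_0r^2I_B(g),
\end{equation}
with $C_0=C_0(d)$. Together with the entropy inequality it gives, for all $Y$ and $a>0$,
\begin{equation}\label{lsi2}
Y\preceq aI_B+\zeta^{-1}\log E_Be^{\zeta Y},\qquad \zeta=C_0r^2/a .
\end{equation}
Let $|\omega|\le1$ be a fixed function on $B$ and let $\xi=[\omega(\eta-m_B)]_B$. Hoeffding's inequality for sampling without replacement \cite{Hoe63} bounds the conditional probability of $|\xi|\ge y$ by $2e^{-r^dy^2/2}$. Hence, using \eqref{lsi2} for the second claim,
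\begin{equation}\label{hoeff}
E_B\exp(cr^d\xi^2)\le2,\qquad \xi^2\preceq C\big(r^{2-d}I_B+r^{-d}\big).
\end{equation}

For a fixed vector field $J$ and $a>0$ we also have
\begin{equation}\label{ibp}
\la J,\nabla\eta\ra\preceq aI+\frac1{8a}\sum_bJ^2(\nabla\eta)^2 .
\end{equation}
The constant matters here, so we check it. Write $k=\sqrt g$ and $k^b(\eta)=k(\eta^b)$. On the bond $b$,
\begin{align*}
\nu[gJ\nabla\eta]&=\tfrac12\nu\big[(k-k^b)(k+k^b)J\nabla\eta\big]\\
&\le2a\,\nu\big[(k-k^b)^2\big]+\frac1{32a}\nu\big[(k+k^b)^2J^2(\nabla\eta)^2\big],
\end{align*}
and the last expectation is at most $4\nu[gJ^2(\nabla\eta)^2]$.

The limit will be identified with the uniqueness theorem for measure-valued solutions. It is due to DiPerna \cite{DiP85}, and we use it in the form given in \cite[Chapter 6]{EGH00}.

\begin{theorem}\label{thm:diperna}
Let $(\mathfrak m_{t,x})$ be a measurable family of probability measures on $[0,1]$, indexed by $(0,T)\times\T^d$. Suppose that
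\[
\int_0^T\!\!\int_{\T^d}\big(\mathfrak m_{t,x}[\Phi]\,\partial_t\varphi+\mathfrak m_{t,x}[q]\cdot\nabla\varphi\big)+\int_{\T^d}\Phi(\rho_0)\varphi(0,\cdot)\ge0
\]
for every smooth convex $\Phi$, with $q'=\Phi'f'$, and every non-negative $\varphi\in C_c^\infty([0,T)\times\T^d)$. Then $\mathfrak m_{t,x}=\delta_{\rho(t,x)}$ almost everywhere, where $\rho$ is the Kruzhkov solution.
\end{theorem}

Finally, after a short time the law of the process has the entropy that corresponds to its profile. The proof of the next lemma is deferred to Section \ref{sec:layer}.

\begin{lemma}[Initial layer]\label{lem:layer}
There are times $t_N\ge1/\eps$ with $t_N=o(N/\eps)$ such that, for every $\varphi\in C(\T^d)$,
\[
N^{-d}\,\E\la\varphi(\cdot/N),\eta_{t_N}\ra\to\int\varphi\rho_0,\qquad \limsup_NN^{-d}H(g_{t_N})\le\int s(\rho_0).
\]
\end{lemma}

\section{Small scale estimate}\label{sec:small}

In this section we bound sums of local functions with rough weights. There is no dynamics here, and $u\in\R^{\Lambda_N}$ is a fixed profile. Fix $R\ge1$ such that $j$ and the function $h$ in \eqref{le} depend only on the sites of $[-R,R]^d$. Set
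\begin{gather*}
z=\eta-u,\qquad v=(\eps/N)^{3/4},\qquad V=V(u)=\min\{1,v+|\nabla u|\},\\
\cD=\|\nabla u\|^2+N^dv^2,\qquad \fl=\begin{cases}1,&d\ge3,\\(\log N)^2,&d=2.\end{cases}
\end{gather*}

\begin{proposition}[Small scale estimate]\label{prop:LT}
There is a map $u\mapsto K=K(u)$ into the symmetric non-negative matrices on $\R^{\Lambda_N}$ which, for each $N$, is smooth and bounded with bounded derivatives. With $\cR=\la z,Kz\ra+\fl\,\cD$, it has the following properties, where $C=C(d,R)$.
\begin{enumerate}[(i)]
\item $\tr K\le C\cD$.
\item If $|\omega|\le1$, then $\la\omega z,K\omega z\ra\preceq C(I+\la z,Kz\ra+\cD)$.
\item For each $x$, let $h_x$ be a function of the configuration in $x+[-R,R]^d$, and let $\delta(x)\ge0$. Suppose that $|h_x|\le V(x)$ and
\begin{equation}\label{hyp}
|\bar h_x(\rho)|+\frac{\bar h_x'(\rho)^2}{V(x)}\le V(x)(\rho-u(x))^2+\delta(x)\qquad\text{for }\rho\in[0,1].
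\end{equation}
Then $\sum_xh_x\preceq C\big(I+\cR+\sum_x\delta(x)\big)$.
\end{enumerate}
\end{proposition}

We shall apply (iii) in two ways. Define the \emph{flux remainder}
\[
\fr=j-f(u)-f'(u)z .
\]
Call a bounded function $k(a,\eta)$ of $a\in\R$ and of the configuration in $[-R,R]^d$ \emph{centred} if its Bernoulli mean at density $\rho$ is $O(|\rho-a|)$, uniformly in $\rho$ and $a$. We also write $k$ for the field $x\mapsto k(u(x),\tau_x\eta)$.

\begin{corollary}\label{cor:two}
If $J$ is a vector field with $|J|\le|\nabla u|$, then
\begin{equation}\label{E1}
\la J,\fr\ra\preceq C(I+\cR).
\end{equation}
If $k$ is centred, $\lambda>0$ and $|\alpha|\le\lambda V$, then
\begin{equation}\label{E2}
\la\alpha,k\ra\preceq C\lambda(I+\cR)+C\lambda^{-1}\sum_x\alpha^2/V .
\end{equation}
\end{corollary}

\begin{proof}
The field $\fr$ is bounded, so the sites with $|\nabla u|>1$ contribute $O(\cD)$ to \eqref{E1}. On the other sites $|J|\le V$. The mean of $\fr$ is $O((\rho-u)^2)$ and its derivative in $\rho$ is $O(|\rho-u|)$. Thus a small multiple of $J\cdot\fr$ satisfies \eqref{hyp} with $\delta=0$. For \eqref{E2}, Young's inequality shows that a small multiple of $\alpha k/\lambda$ satisfies \eqref{hyp} with $\delta=\alpha^2/(\lambda^2V)$.
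\end{proof}

We first construct a matrix $K_G$ for an arbitrary weight $G:\Lambda_N\to(0,1]$ in place of $V$. At the end we make the dependence on $u$ smooth.

\subsection{Choice of the scales (Covering)}

Choose an integer $m$ with $N/2<(2R+1)2^m\le N$. A \emph{root} is a cube of side $(2R+1)2^m$ in $\Lambda_N$. We subdivide it dyadically, down to \emph{terminal} cubes of side $2R+1$. We fix a family of at most $(4R+2)^d$ roots such that every cube $x+[-R,R]^d$ is terminal in one of them, and we assign $x$ to one such root.

Let $p=1+d/2$ and $G(B)=\sum_{x\in B}G(x)$. Call a dyadic cube $B$ of side $r$ \emph{light} if it is terminal or if $r^2\sum_BG^p\le1$. Otherwise call it \emph{heavy}. Children of light cubes are light, and the maximal light cubes $Q$ partition each root. We denote their sides by $\ell=\ell_Q$.

\begin{lemma}\label{lem:cover}
If $B\subset Q$ is a dyadic cube of side $r$, then
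\begin{equation}\label{morrey}
r^{2-d}G(B)\lesssim(r/\ell)^{2/p}.
\end{equation}
Moreover, $\sum_Q\ell_Q^{-2}\lesssim\|G\|^2+N^{-2}$.
\end{lemma}

\begin{proof}
We have $\sum_QG^p\lesssim\ell^{-2}$. For terminal $Q$ this follows from $G\le1$. H\"older's inequality and the identity $2-d/p=2/p$ give \eqref{morrey}.

A light root contributes $O(N^{-2})$ to the sum. Every other $Q$ is a child of a heavy cube. Every heavy cube contains a minimal heavy cube $B$, and the sum of $(\text{side})^{-2}$ over $B$ and its ancestors is at most $\frac43r^{-2}\le\frac43\sum_BG^p$. The minimal heavy cubes of a root are disjoint, and $G^p\le G^2$.
\end{proof}

Define $K_G$ by
\[
\la\phi,K_G\phi\ra=\sum_QG(Q)[\phi]_Q^2,
\]
where the sum runs over the maximal light cubes of all roots. By Lemma \ref{lem:cover},
\begin{equation}\label{trace}
\tr K_G=\sum_QG(Q)\ell_Q^{-d}\lesssim\|G\|^2+N^{-2}.
\end{equation}
Let $p'$ be the conjugate exponent of $p$, so that $2p'=2+4/d$. The discrete Sobolev--Poincar\'e inequality bounds $\|u-[u]_Q\|_{\ell^{2p'}(Q)}^2$ by $C\ell^{2/p}\sum_Q|\nabla u|^2$. With H\"older's inequality this gives
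\begin{equation}\label{sobolev}
\sum_{x\in Q}G(x)\big(u(x)-[u]_Q\big)^2\lesssim\sum_Q|\nabla u|^2 .
\end{equation}

\subsection{Summing over the scales (Telescoping)}

Set $\cD_G=\|\nabla u\|^2+\|G\|^2+N^{-2}$.

\begin{lemma}\label{lem:tele}
Suppose that the $h_x$ satisfy the hypotheses of Proposition \ref{prop:LT}\textup{(iii)} with $G$ in place of $V$. Then
\[
\sum_xh_x\preceq C\Big(I+\la z,K_Gz\ra+\fl\,\cD_G+\sum_x\delta(x)\Big).
\]
\end{lemma}

\begin{proof}
We treat one root at a time, and set $h_x=0$ for the sites that are not assigned to it. Each remaining $h_x$ depends on a single terminal cube. Fix a maximal light cube $Q$. For dyadic $B\subset Q$ of side $r$, put
\[
Z_B=E_B\sum_{x\in B}h_x,\qquad D_B=\sum_{x\in B}\big(G(x)(m_B-u(x))^2+\delta(x)\big).
\]
Let $Y_B=\sum_{x\in B}h_x-Z_B$ if $B$ is terminal. Otherwise let $Y_B=\sum_{B'}Z_{B'}-Z_B$, where $B'$ runs over the children of $B$. Then
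\begin{equation}\label{tele}
\sum_{x\in Q}h_x=Z_Q+\sum_{B\subset Q}Y_B,\qquad E_BY_B=0 .
\end{equation}

\emph{The top scale.} Comparing sampling with and without replacement, we find
\begin{equation}\label{ens}
Z_B=\sum_{x\in B}\bar h_x(m_B)+O\big(G(B)r^{-d}\big).
\end{equation}
Hence $Z_Q\le D_Q+CG(Q)\ell^{-d}$. By \eqref{sobolev},
\begin{equation}\label{DQ}
D_Q\lesssim G(Q)[z]_Q^2+\sum_Q\big(|\nabla u|^2+\delta\big).
\end{equation}

\emph{One increment.} Let $\xi_B$ be the maximum of $|m_{B'}-m_B|$ over the children $B'$, and let $\xi_B=0$ if $B$ is terminal. It satisfies \eqref{hoeff}, with different constants. We have $|\bar h_x''|\lesssim G(x)$. By \eqref{hyp} and the Cauchy--Schwarz inequality, $\sum_{x\in B}|\bar h_x'(m_B)|\le(G(B)D_B)^{1/2}$. A Taylor expansion in \eqref{ens} therefore gives
\[
|Y_B|\lesssim G(B)\big(\xi_B^2+r^{-d}\big)+\big(G(B)D_B\big)^{1/2}\xi_B .
\]
For terminal $B$ this bound is immediate from $|h_x|\le G(x)$. In other words $|Y_B|\le y_1X^2+y_2X$, where
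\[
X=1+cr^{d/2}\xi_B,\qquad y_1=CG(B)r^{-d},\qquad y_2^2=CG(B)r^{-d}D_B,
\]
and $c$ is so small that $E_Be^{X^2}\le C$. Note that $y_2$ depends on $\eta$ only through $m_B$.

If $\zeta y_1\le1/4$, then $\zeta|Y_B|\le X^2/2+\zeta^2y_2^2$. From $e^y\le1+y+y^2e^{|y|}$ and $E_BY_B=0$ we obtain
\begin{equation}\label{mgf}
\log E_Be^{\zeta Y_B}\le\log\Big(1+C\zeta^2(y_1^2+y_2^2)e^{\zeta^2y_2^2}\Big)\lesssim\zeta^2(y_1^2+y_2^2).
\end{equation}
Let $\pi_r=r^{-1/2}$ if $d\ge3$, and $\pi_r=1/\log N$ if $d=2$. Summing over the dyadic sides,
\begin{equation}\label{pi}
\sum_r\pi_r\lesssim1,\qquad\sum_rr^{2-d}/\pi_r\lesssim\fl .
\end{equation}
We apply \eqref{lsi2} with $a_B=C_1\big(\pi_r+(r/\ell)^{1/p}\big)$. By \eqref{morrey}, the condition $\zeta y_1\le1/4$ holds if $C_1$ is large. So \eqref{mgf} yields
\begin{equation}\label{YB}
Y_B\preceq a_BI_B+Ck_B\big(G(B)r^{-d}+D_B\big),\qquad k_B:=\frac{r^{2-d}G(B)}{a_B}\lesssim(r/\ell)^{1/p}.
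\end{equation}

\emph{Summation.} By \eqref{pi} we have $\sum_Ba_BI_B\lesssim I_Q$. Since $G(B)^2\le r^d\sum_BG^2$, \eqref{pi} also gives
\begin{equation}\label{floor}
\sum_Bk_BG(B)r^{-d}\lesssim\fl\sum_QG^2 .
\end{equation}
For each site, the sum of $k_B$ over the cubes that contain it is bounded. Therefore
\[
\sum_Bk_BD_B\lesssim D_Q+\sum_Bk_BG(B)(m_B-m_Q)^2 .
\]
Let $B'$, of side $r'$, run over the strict ancestors of $B$ inside $Q$, including $Q$. By the Cauchy--Schwarz inequality and \eqref{hoeff},
\[
(m_B-m_Q)^2\le C\sum_{B'}(r'/r)^{\frac1{2p}}\xi_{B'}^2\preceq Cr^{-d}+C\sum_{B'}(r'/r)^{\frac1{2p}}(r')^{2-d}I_{B'} .
\]
We multiply by $k_BG(B)$ and sum over $B$. The terms with $r^{-d}$ are bounded by \eqref{floor}. By \eqref{YB} and \eqref{morrey}, the coefficient of a given $I_{B'}$ is at most
\[
C(r')^{2-d}G(B')\sum_{r<r'}(r'/r)^{\frac1{2p}}(r/\ell)^{\frac1p}\lesssim(r'/\ell)^{3/p}.
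\]
These terms add up to at most $CI_Q$. We have shown that
\[
\sum_{x\in Q}h_x\preceq C\Big(I_Q+D_Q+G(Q)\ell^{-d}+\fl\sum_QG^2\Big).
\]
It remains to sum over $Q$ and over the roots, using \eqref{DQ} and \eqref{trace}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:LT}}

For $|\omega|\le1$ we decompose
\[
[\omega z]_Q=[\omega(\eta-m_Q)]_Q+[\omega]_Q[z]_Q+\big[\omega([u]_Q-u)\big]_Q .
\]
We use \eqref{hoeff} for the first term and the Poincar\'e inequality for the third. Since $G(Q)\lesssim\ell^{d-2}$, this and \eqref{trace} give
\begin{equation}\label{iiG}
\la\omega z,K_G\,\omega z\ra\preceq C\big(I+\la z,K_Gz\ra+\cD_G\big).
\end{equation}

The map $u'\mapsto K_{V(u')}$ is bounded and measurable. Let $K$ be its convolution with a smooth probability density on $\R^{\Lambda_N}$. Because $V\ge v>0$, we can take the support of this density so small that
\[
V(u)/2\le V(u')\le2V(u)
\]
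for every $u'$ that contributes to $K(u)$. For $G=V(u')$ we then have $\cD_G\lesssim\cD$, since $N^dv^2\ge N^{d-3}\ge N^{-2}$. If the $h_x$ satisfy the hypotheses of (iii), then the $h_x/2$ satisfy those of Lemma \ref{lem:tele}. Averaging \eqref{trace}, \eqref{iiG} and Lemma \ref{lem:tele} over $u'$ proves (i), (ii) and (iii). \qed

\section{Entropy inequalities}\label{sec:entropy}

We now construct the reference profile and prove its entropy inequalities. In this section we move the origin of time to the time $t_N$ of Lemma \ref{lem:layer}. This does not affect \eqref{le}. The process is now defined for $t\ge-1/\eps$, and
\begin{equation}\label{prepared}
N^{-d}\,\E\la\varphi(\cdot/N),\eta_0\ra\to\int\varphi\rho_0,\qquad H(g_0)\le N^d\int s(\rho_0)+o(N^d).
\end{equation}
Let $T_N=TN/\eps$. Time integrals of microscopic quantities without limits are over $[0,T_N]$.

We first regularise the entropy $s$ near $0$ and $1$. Let $\chi(\rho)=\rho(1-\rho)$, so that $s''=1/\chi$. For small $\gamma>0$ choose a smooth $\chi_\gamma:\R\to[\gamma/2,1]$ such that $\chi_\gamma=\chi+\gamma$ on $[0,1]$, $|\chi_\gamma'|\le2$, and $\chi_\gamma'$ has compact support. Define $\sigma$ by
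\[
\sigma''=1/\chi_\gamma,\qquad\sigma(1/2)=\sigma'(1/2)=0 .
\]
Then $0\le\sigma\le s$ on $[0,1]$, and
\[
\delta_\gamma:=\gamma+\sup_{[0,1]}(s-\sigma)\to0\qquad\text{as }\gamma\to0 .
\]
We assume that $\delta_\gamma\le1$. Choose a continuous $\rho_\gamma:\T^d\to[0,1]$ so close to $\rho_0$ in $L^2$ that
\begin{equation}\label{rhogamma}
\int\big(\sigma(\rho_\gamma)+\sigma'(\rho_\gamma)(\rho_0-\rho_\gamma)\big)\ge\int s(\rho_0)-\delta_\gamma .
\end{equation}

Set $\theta=\eps^{1/24}$ and $\kappa=\theta^4$. Let $\beta$ be a standard Brownian motion in $\R^{\Lambda_N}$, independent of $\eta$. The \emph{reference profile} is the solution of
\begin{equation}\label{filter}
\mathrm du=\Big(-\eps f'(u)\cdot\nabla u+\chi_\gamma(u)\big(\Delta w+\kappa Kz\big)\Big)\dd t+\theta\,\chi_\gamma(u)\sqrt K\dd\beta
\end{equation}
with $u_0(x)=\rho_\gamma(x/N)$, where
\[
w=\sigma'(u),\qquad z=\eta-u,\qquad K=K(u).
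\]
The matrix $\sqrt{K(u)}$ is Lipschitz in $u$, because $K$ is non-negative and has bounded second derivatives \cite[Theorem 5.2.3]{SV79}. So the coefficients of \eqref{filter} are locally Lipschitz with linear growth. There is a unique global solution, and it has finite moments of all orders. Its macroscopic version is
\[
U(t,x)=\hat u_{tN/\eps}(\lfloor Nx\rfloor).
\]

From now on $N\to\infty$ with $\gamma$ fixed. Constants and $o(\cdot)$ terms may depend on $\gamma$, except for constants denoted by $C_*$.

\begin{theorem}[Approximate entropy inequality]\label{thm:approx}
For $h$ and $\varphi$ as in \eqref{le},
\begin{equation}\label{replace}
\E\Big|\int_0^TN^{-d}\sum_x\varphi(t,x/N)\,h(\tau_x\eta_{tN/\eps})\dd t-\int_0^T\!\!\int_{\T^d}\varphi\,\bar h(U)\Big|\to0 .
\end{equation}
For $\Phi$, $q$ and $\varphi$ as in Theorem \ref{thm:diperna}, there is $C_*$, independent of $\gamma$, such that
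\begin{equation}\label{approx}
\liminf_N\E\int_0^T\!\!\int_{\T^d}\big(\Phi(U)\partial_t\varphi+q(U)\cdot\nabla\varphi\big)+\int_{\T^d}\Phi(\rho_0)\varphi(0,\cdot)\ge-C_*\sqrt{\delta_\gamma}.
\end{equation}
\end{theorem}

Before proving this we deduce the main result.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $d_\gamma=\limsup_N\E\|U-\rho\|_{L^1((0,T)\times\T^d)}$. Choose a subsequence that attains this limit and along which the laws of $U(t,x)$ converge, as Young measures, to some $\mathfrak m^\gamma$. Then
\[
d_\gamma=\int_0^T\!\!\int_{\T^d}\mathfrak m^\gamma_{t,x}\big[\,|\cdot-\rho(t,x)|\,\big].
\]
By \eqref{approx}, every limit point of $\mathfrak m^\gamma$ as $\gamma\to0$ satisfies the hypothesis of Theorem \ref{thm:diperna}. Hence $d_\gamma\to0$. By \eqref{replace}, the upper limit of the left hand side of \eqref{le} is at most $C_*d_\gamma$. It does not depend on $\gamma$, so \eqref{le} follows.

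For \eqref{hl} we return to the original clock, and we may take $\varphi$ smooth. By \eqref{cons}, the process $t\mapsto N^{-d}\la\varphi(\cdot/N),\eta_{tN/\eps}\ra$ is the sum of a uniformly Lipschitz function and a martingale of variance $O(N^{-d}/(\eps N))$. Together with Doob's inequality and \eqref{le} for $h=\eta(0)$, this gives \eqref{hl}.
\end{proof}

The rest of this section proves Theorem \ref{thm:approx}. We measure all errors against
\[
\sM=N^d+\sG+\sE,\quad\text{where}\quad\sG=\kappa\,\E\int\la z,Kz\ra\dd t,\quad\sE=\E\int\la\nabla w,\nabla u\ra\dd t .
\]
These quantities are finite, and we shall see that $\sM\le8N^d$. Since $\sigma''\ge1$, we have $\nabla w\nabla u\ge(\nabla u)^2$ on each bond. Moreover $T_Nv^2\to0$, and $\theta^6\fl\to0$ by Assumption \ref{ass}(b). Therefore
\begin{equation}\label{budget}
\E\int\cD\dd t\lesssim\sM,\qquad\E\int\cR\dd t\lesssim(\theta^{-4}+\fl)\,\sM=o(\theta^{-6}\sM).
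\end{equation}

\subsection{The cost of the feedback (Decoupling)}

Let $\P$ be the joint law of the paths $(\eta,u)$ up to time $T_N$. Let $\P_0$ be their joint law when the term $\kappa Kz$ is deleted from \eqref{filter}. Under $\P_0$ the two paths are independent. The deleted drift amounts to shifting $\mathrm d\beta$ by $\kappa\theta^{-1}\sqrt Kz\dd t$. By Girsanov's theorem, the relative entropy $\sH$ of $\P$ with respect to $\P_0$ satisfies
\begin{equation}\label{girsanov}
\sH\le\tfrac12\kappa^2\theta^{-2}\,\E\int\la z,Kz\ra\dd t=\tfrac12\theta^2\sG .
\end{equation}

In the next lemma, $W_t$, $W_t'$ and $\psi$ are functions of a configuration. They may depend measurably on the whole path of $u$, with at most polynomial growth for $W_t$, $W'_t$ and $\log\psi$. The relation $\preceq$ is understood with that path frozen.

\begin{lemma}\label{lem:decouple}
Let $0<\vartheta<1$, and let $\psi$ be a positive probability density with respect to $\nu$. If $W_t\preceq(1-\vartheta)I$ for all $t$, then
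\begin{equation}\label{sharp}
\E\int W_t(\eta_t)\dd t+\E\log\psi(\eta_{T_N})\le H(g_0)+\sH/\vartheta .
\end{equation}
If instead $\pm W_t\preceq aI+W_t'$ for both signs and some constant $a>0$, then
\begin{equation}\label{crude}
\E\Big|\int W_t(\eta_t)\dd t\Big|\le4a\sM+\E\int W_t'(\eta_t)\dd t .
\end{equation}
\end{lemma}

\begin{proof}
We condition on $u$ under $\P_0$ and apply Lemma \ref{lem:FK}. This gives $\E_0e^{\vartheta X}\le1$ for
\[
X=\int W_t(\eta_t)\dd t+\log\psi(\eta_{T_N})-\log g_0(\eta_0).
\]
The entropy inequality yields $\vartheta\,\E X\le\sH$, which is \eqref{sharp}.

For \eqref{crude}, take $\vartheta=1/2$ and $\psi=1$, and let $X_\pm$ correspond to $(\pm W-W')/(2a)$. Then $\E_0\exp(\frac12\max X_\pm)\le2$, so $\E\max X_\pm\le2\sH+2\log2$. We conclude with $H(g_0)\le N^d\log2$ and \eqref{girsanov}.
\end{proof}

\subsection{Negligible terms}

A \emph{weight} is a function $\omega$ of time and of sites or bonds that is bounded uniformly in $N$. It may depend measurably on the path of $u$, but it has no other dependence on $\eta$. A bond is \emph{flat} if $|\nabla_iu(x)|\le\theta^8$, and \emph{steep} otherwise. We write $\sum_\flat$ and $\sum_\sharp$ for the sums over flat and steep bonds.

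\begin{lemma}\label{lem:neg}
Let $\omega$ be a weight and let $k$ be centred. In \eqref{n3}, $k$ may depend on the direction of the bond. Then
\begin{align}
\E\Big|\int\eps\la\omega\nabla u,\fr\ra\dd t\Big|&=o(\sM),\label{n1}\\
\E\Big|\int\frac\eps N\la\omega,k\ra\dd t\Big|&=o(\sM),\label{n2}\\
\E\Big|\int\sum\nolimits_\flat\omega(\nabla u)^2k\dd t\Big|&=o(\sM),\label{n3}\\
\E\int\sum\nolimits_\sharp\omega\nabla u\nabla\eta\dd t&=o(\sM).\label{n4}
\end{align}
\end{lemma}

\begin{proof}
The bound \eqref{n1} follows from \eqref{E1}, \eqref{crude} and \eqref{budget}.

For \eqref{n2} we use \eqref{E2} with $\lambda=(N/\eps)^{7/8}$. This is allowed because $\lambda V\ge\lambda v=(N/\eps)^{1/8}\to\infty$. By \eqref{crude} and \eqref{budget}, the left hand side of \eqref{n2} is at most
\[
(\eps/N)^{1/8}\big(o(\theta^{-6}\sM)+CN^d\big),
\]
and $(\eps/N)^{1/8}\le\eps^{1/4}=\theta^6$.

For \eqref{n3} we use \eqref{E2} in each direction, with $\alpha=\omega(\nabla u)^2$ on flat bonds and $\lambda=\theta^6$. Here $|\alpha|\lesssim\theta^8V$ and $\sum\alpha^2/V\lesssim\theta^8\cD$. Hence
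\begin{equation}\label{cubic}
\pm\sum\nolimits_\flat\omega(\nabla u)^2k\preceq C\theta^6(I+\cR)+C\theta^2\cD,
\end{equation}
and we conclude as before.

For \eqref{n4} we use that stirring smooths $\eta$ on small scales. The bonds with $|\nabla u|>|\log\eps|$ contribute $O(\sE/|\log\eps|)$. Let $J=\omega\nabla u$ on the remaining steep bonds, and let $J=0$ on all other bonds and at times outside $[0,T_N]$. Then
\[
\|J\|_{\ell^1}\lesssim\theta^{-8}\|\nabla u\|^2,\qquad\|J\|^2\lesssim\|\nabla u\|^2,\qquad\|J\|_\infty\lesssim|\log\eps| .
\]
We insert \eqref{duhamel} with $\tau=1/\eps$ into $\int\la J,\nabla\eta\ra\dd t$. The gradients of the first two terms of \eqref{duhamel} are bounded pointwise by $C(\eps^{1/2}+\eps|\log\eps|)\lesssim\theta^{12}$. These terms therefore contribute $O(\theta^4\sE)$.

Since $M$ has paths of finite variation, we can exchange the integrals in the last term. It equals
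\[
\int_{-\tau}^{T_N}\la\phi_s,\mathrm dM_s\ra,\qquad\phi_s=-\int_s^{s+\tau}e^{(t-s)\Delta}\dv J_t\dd t .
\]
The kernel bound gives $\|\nabla\phi\|_\infty\lesssim|\log\eps|^2$. The Fourier transform in space and Young's inequality in time give $\int_{-\tau}^{T_N}\|\nabla\phi\|^2\le\int\|J\|^2$.

Under $\P_0$, given $u$, the function $\phi$ is deterministic, and $\theta\|\nabla\phi\|_\infty\le1$. The exponential martingale of the jump process then shows that
\[
\E_0\exp\Big(\theta\int_{-\tau}^{T_N}\la\phi_s,\mathrm dM_s\ra-C\theta^2\int_{-\tau}^{T_N}\|\nabla\phi_s\|^2\dd s\Big)\le1 .
\]
By the entropy inequality and \eqref{girsanov}, the last term has expectation at most $\sH/\theta+C\theta\sE\lesssim\theta\sM$. Replacing $\omega$ by $-\omega$ gives the lower bound.
\end{proof}

\subsection{The entropy balance}

For a smooth function $\Phi$ and $q'=\Phi'f'$, put $\Gamma=\Phi''\chi_\gamma$ and
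\begin{gather*}
\fe=\Phi(u)+\Phi'(u)z,\qquad\fq=q(u)+\Phi'(u)\big(j-f(u)\big),\\
\fp=\kappa\,\Gamma(u)z\,Kz-\nabla\Phi'(u)\cdot\nabla\eta-\nabla w\cdot\nabla\big(\Gamma(u)z\big).
\end{gather*}

\begin{lemma}\label{lem:balance}
Let $\phi$ be a deterministic function on $[0,T_N]\times\Lambda_N$, smooth in time and bounded uniformly in $N$. Suppose either that $\Phi''$ has compact support, or that $\Phi=\sigma$ and $\phi=1$. Then
\begin{multline*}
\E\la\phi,\fe\ra\Big|_{t=0}^{t=T_N}=\E\int\Big(\la\partial_t\phi,\fe\ra+\eps\la\nabla\phi,\fq\ra+\la\phi,\fp\ra\Big)\dd t\\
+\E\int\big\la\nabla\phi,\,-\Phi'(u)\nabla\eta+O(|\nabla u|)\big\ra\dd t+o(\sM).
\end{multline*}
\end{lemma}

\begin{proof}
The process $u$ is continuous and $\eta$ is of pure jump type. By It\^o's formula, at each site,
\[
\mathrm d\fe=\Phi'(u)\dd\eta+\Phi''(u)z\dd u+\tfrac12\big(\Phi'''(u)z-\Phi''(u)\big)\theta^2\chi_\gamma(u)^2K(x,x)\dd t .
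\]
The factor $\Phi'''(u)z-\Phi''(u)$ is bounded. So the last term contributes $O(\theta^2\sM)$, by Proposition \ref{prop:LT}(i) and \eqref{budget}. By \eqref{cons} and \eqref{filter}, the first two terms, tested with $\phi$, have drift
\begin{multline*}
\big\la\nabla(\phi\Phi'(u)),\eps j-\nabla\eta\big\ra-\eps\big\la\phi\Phi''(u)z,f'(u)\cdot\nabla u\big\ra\\
-\big\la\nabla(\phi\Gamma(u)z),\nabla w\big\ra+\kappa\la\phi\Gamma(u)z,Kz\ra .
\end{multline*}
We expand with the rule $\nabla_i(\phi F)=\phi\nabla_iF+F(\cdot+e_i)\nabla_i\phi$. If $\Phi''$ has compact support, then $\Gamma(u)z$ is bounded, and otherwise $\nabla\phi=0$. So the terms that contain $\nabla\phi$ add up to
\[
\big\la\nabla\phi,\ \Phi'(u)(\eps j-\nabla\eta)+O(|\nabla u|)\big\ra .
\]
The other terms add up to $\la\phi,\fp\ra$ plus $\eps$ times the pairing of $\phi$ with
\[
\nabla\Phi'(u)\cdot j-\Phi''(u)z\,f'(u)\cdot\nabla u=\Phi''(u)\nabla u\cdot\fr+\sum_i\nabla_i\Psi_i(u)+O(|\nabla u|^2).
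\]
Here $\Psi=\Phi'f-q$, so that $\Psi'=\Phi''f$. The first term on the right contributes $o(\sM)$ by \eqref{n1}, and the third contributes $O(\eps\sM)$. After summation by parts, the second gives $-\eps\la\nabla\phi,\Psi(u)+O(|\nabla u|)\ra$. Finally, $\Phi'(u)j-\Psi(u)=\fq$.
\end{proof}

\subsection{The relative entropy estimate}

Split $\sE=\sE_\flat+\sE_\sharp$ into the contributions of flat and steep bonds. For a weight $\omega$ define
\[
\sX(\omega)=\E\int\sum\nolimits_\flat\omega\,\nabla w\,(\nabla\eta-\nabla u)\dd t .
\]

\begin{proposition}\label{prop:relent}
For large $N$ we have $\sM\le8N^d$. Moreover, for every weight with $|\omega|\le1$,
\[
\sG+\sE_\sharp\le\big(\delta_\gamma+o(1)\big)N^d,\qquad|\sX(\omega)|\le\big(3\sqrt{\delta_\gamma}+o(1)\big)N^d .
\]
\end{proposition}

\begin{proof}
Set
\[
F_t=\sum_x\big(\sigma(u_t)+w_tz_t\big),\qquad\sB=\E\int\sum\nolimits_\flat\nabla w\nabla\eta\dd t .
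\]
We apply Lemma \ref{lem:balance} with $\Phi=\sigma$, for which $\Gamma=1$. Since $\nabla w$ is a weight times $\nabla u$, \eqref{n4} removes the steep part of $\la\nabla w,\nabla\eta\ra$. We obtain
\begin{equation}\label{global}
\E F_{T_N}-\E F_0=\sG+\sE_\flat+\sE_\sharp-2\sB+o(\sM).
\end{equation}
By \eqref{prepared} and \eqref{rhogamma}, and by convexity of $\sigma$,
\begin{equation}\label{ends}
H(g_0)-\E F_0\le(\delta_\gamma+o(1))N^d,\qquad F_{T_N}\le\sum_x\sigma(\eta_{T_N})\le N^d\log2 .
\end{equation}

Next we use the entropy dissipation with its sharp constant. Apply \eqref{ibp} with $a=1-2\theta$, with $J=(2+\omega)\nabla w$ on flat bonds, and with $J=0$ on steep bonds. The function $\frac12(\nabla_i\eta)^2-\chi(\hat u)$ is centred, so \eqref{cubic} lets us replace $\frac12(\nabla\eta)^2$ by $\chi(\hat u)$. On flat bonds,
\[
\chi(\hat u)(\nabla w)^2\le\chi_\gamma(u)(\nabla w)^2=\big(1+O(\theta^8)\big)\nabla w\nabla u .
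\]
Since $C\theta^6\le\theta$ for large $N$, we arrive at
\[
W:=\sum\nolimits_\flat\Big((2+\omega)\nabla w\nabla\eta-\big(1+\tfrac\omega2\big)^2\nabla w\nabla u\Big)\preceq(1-\theta)I+C\theta^6\cR+C\theta\cD .
\]
By \eqref{sharp} with $\vartheta=\theta$, together with \eqref{budget} and \eqref{girsanov},
\begin{equation}\label{star}
\E\int W\dd t+\E\log\psi(\eta_{T_N})\le H(g_0)+o(\sM).
\end{equation}

We use \eqref{star} twice. First take $\omega=-1$ and $\psi=1$. This gives $\sB\le\frac14\sE_\flat+N^d\log2+o(\sM)$. We insert this in \eqref{global} and use \eqref{ends} and $H(g_0)\ge0$:
\[
\sG+\tfrac12\sE\le(3\log2+1)N^d+o(\sM).
\]
Hence $\sM\le8N^d$ for large $N$.

Now take the product density
\[
\psi(\eta)=\prod_x\frac{2e^{w(x)\eta(x)}}{1+e^{w(x)}},\qquad w=w_{T_N}.
\]
Since $\sigma\le s$ on $[0,1]$ and $w=\sigma'(u)$,
\[
\log\frac{1+e^w}2=\sup_{\rho\in[0,1]}\big(w\rho-s(\rho)\big)\le\sup_{\rho\in\R}\big(w\rho-\sigma(\rho)\big)=wu-\sigma(u).
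\]
Therefore $\log\psi(\eta_{T_N})\ge F_{T_N}$. Expanding the square in $W$, we also have
\[
\E\int W\dd t\ge2\sB-\sE_\flat+\sX(\omega)-\tfrac14\|\omega\|_\infty^2\,\sE_\flat .
\]
We combine these two facts with \eqref{star}, \eqref{global} and \eqref{ends}. The terms $2\sB-\sE_\flat$ cancel, and
\[
\sG+\sE_\sharp+\sX(\omega)\le\big(\delta_\gamma+2\|\omega\|_\infty^2+o(1)\big)N^d .
\]
The choice $\omega=0$ gives the bound on $\sG+\sE_\sharp$. Replacing $\omega$ by $\pm\sqrt{\delta_\gamma}\,\omega$ gives the bound on $\sX$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:approx}}

By Proposition \ref{prop:relent}, every $o(\sM)$ is now $o(N^d)$. The function $h-\bar h(\hat u)$ is centred, so \eqref{replace} follows from \eqref{n2}.

For \eqref{approx}, we modify $\Phi$ outside $[0,1]$ so that $\Phi''$ is non-negative and compactly supported. Then $\Gamma\ge0$, and $\Gamma$ is bounded, Lipschitz and compactly supported, all uniformly in $\gamma$. We apply Lemma \ref{lem:balance} with $\phi_t(x)=\varphi(\eps t/N,x/N)$ and examine its terms in turn.

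\emph{The transport terms.} The functions $\fe-\Phi(\hat u)$ and $\fq-q(\hat u)$ are bounded. They are centred, because $|u-\hat u|\le|u-\rho|$ for $\rho\in[0,1]$. By \eqref{n2},
\[
\E\int\big(\la\partial_t\phi,\fe\ra+\eps\la\nabla\phi,\fq\ra\big)\dd t=N^d\,\E\int_0^T\!\!\int_{\T^d}\big(\Phi(U)\partial_t\varphi+q(U)\cdot\nabla\varphi\big)+o(N^d).
\]

\emph{The viscous flux.} We sum by parts in the term that contains $\nabla\eta$. The integrand in the second line of Lemma \ref{lem:balance} is then $O(N^{d-2}+N^{-1}\sum_x|\nabla u|)$. By the Cauchy--Schwarz inequality, its contribution is $O(N^d(\eps N)^{-1/2})=o(N^d)$.

\emph{The boundary terms.} The function $\phi$ vanishes at time $T_N$. By \eqref{prepared} and convexity,
\[
N^{-d}\,\E\la\phi_0,\fe_0\ra\to\int\varphi(0,\cdot)\big(\Phi(\rho_\gamma)+\Phi'(\rho_\gamma)(\rho_0-\rho_\gamma)\big)\le\int\varphi(0,\cdot)\Phi(\rho_0).
\]

\emph{The production.} In view of the three previous steps, \eqref{approx} follows once we show that
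\begin{equation}\label{prod}
\E\int\la\phi,\fp\ra\dd t\le\big(C_*\sqrt{\delta_\gamma}+o(1)\big)N^d .
\end{equation}
For the feedback term, let $\omega=\phi\Gamma(u)$. Then $2\la\omega z,Kz\ra\le\la z,Kz\ra+\la\omega z,K\omega z\ra$. By Proposition \ref{prop:LT}(ii), \eqref{crude} and \eqref{budget},
\[
\kappa\,\E\int\la\omega z,Kz\ra\dd t\le C_*\sG+O(\kappa N^d).
\]
By the product rule, the rest of $\fp$ is, on the bond $(x,i)$,
\begin{equation}\label{bond}
-\big(\nabla\Phi'(u)+\Gamma(u)\nabla w\big)\nabla\eta+\Gamma(u)\nabla w\nabla u-z(x+e_i)\,\nabla\Gamma(u)\,\nabla w .
\end{equation}

Consider first the steep bonds. The first term of \eqref{bond} is negligible by \eqref{n4}. If $\nabla\Gamma(u)\ne0$, then $u$ lies in the support of $\Gamma$ at one end of the bond, so $|z(x+e_i)|\le C_*+|\nabla_iu|$. Also $|\nabla_i\Gamma(u)|\le C_*\min\{1,|\nabla_iu|\}$. The last two terms of \eqref{bond} are thus at most $C_*\nabla w\nabla u$. Altogether the steep bonds contribute at most $C_*\sE_\sharp+o(N^d)$.

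On flat bonds, the last term of \eqref{bond} vanishes unless $|u(x)|\le C_*$. It is therefore $O(|\nabla_iu|^3)$ plus a weight times $(\nabla_iu)^2$ times the centred function
\[
\big(\eta(x+e_i)-u(x)\big)\mathbf 1_{|u(x)|\le C_*}.
\]
The cubic part contributes $O(\theta^8\sM)$, and the other part is negligible by \eqref{n3}. Next, $\nabla\Phi'(u)-\Gamma(u)\nabla w$ is a weight times $(\nabla u)^2$, and $\nabla\eta$ is centred. So \eqref{n3} lets us replace $\nabla\Phi'(u)$ by $\Gamma(u)\nabla w$. What remains of \eqref{bond} is
\[
-2\Gamma(u)\nabla w\,(\nabla\eta-\nabla u)-\Gamma(u)\nabla w\nabla u .
\]
The second term is non-positive because $\Phi$ is convex, and $\phi\ge0$. We conclude that
\[
\E\int\la\phi,\fp\ra\dd t\le C_*(\sG+\sE_\sharp)-2\sX\big(\phi\Gamma(u)\big)+o(N^d).
\]
Since $|\phi\Gamma(u)|\le C_*$, Proposition \ref{prop:relent} gives \eqref{prod}. \qed

\section{Proofs of Lemma \ref{lem:layer} and Theorem \ref{thm:entropy}}\label{sec:layer}

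In this section we use the original clock. Both proofs rest on two inequalities. The first is the usual entropy production bound. Since $\nu$ is invariant for $A$,
\begin{equation}\label{dissip}
\frac{\mathrm d}{\mathrm dt}H(g_t)\le-I(g_t),\qquad\text{so that}\qquad\int_0^\infty I(g_t)\dd t\le N^d\log2 .
\end{equation}
The second holds for every density $g$ and every $1\le n\le N$:
\begin{equation}\label{blocks}
H(g)\le C_0n^2I(g)+\sum_x\nu\big[g\,s(\eta^n(x))\big]+CN^d\Big(\frac{\log(2n)}{n^d}+\frac nN\Big).
\end{equation}
To prove it, tile $\Lambda_N$ by cubes $B$ of side $n$, leaving $O(nN^{d-1})$ sites uncovered. Condition on all the $m_B$ and on the uncovered sites. By tensorisation and \eqref{lsi}, the conditional relative entropy is at most $C_0n^2I(g)$. The relative entropy of the conditioning variables is at most the mean of $-\log$ of their $\nu$-probability. Each cube contributes at most $n^ds(m_B)+\log(n^d+1)$ to this, and each uncovered site contributes $\log2$. Averaging over the translates of the tiling gives \eqref{blocks}.

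\begin{proof}[Proof of Lemma \ref{lem:layer}]
Let $n=\max\{n_N,\lceil\eps^{-1/2}\rceil\}$, so that $n\to\infty$ and $\eps n\to0$. Let $t_*=n/\eps$, so that $n^2\ll t_*\ll\eps^{-2}\ll N/\eps$. By \eqref{dissip} there is $t_N\in[t_*,2t_*]$ with $n^2I(g_{t_N})=o(N^d)$.

We use \eqref{duhamel} with $t=\tau=t_N$ and average over cubes of side $n$. The term with the current is $O(\eps\sqrt{t_*})=o(1)$. If $\phi$ is the normalised indicator of such a cube, then the averaged martingale term has variance at most
\[
C\int_0^\infty\|\nabla e^{t\Delta}\phi\|^2\dd t\le Cn^{-d}.
\]
Moreover $e^{t_N\Delta}(\eta_0-\eta_0^{n_N})=O(n_N/\sqrt{t_*})=o(1)$. Since $n\ll\sqrt{t_*}\ll N$, Assumption \ref{ass}(c) and the continuity of translations in $L^1$ give
\[
\E\int_{\T^d}\big|\eta^n_{t_N}(\lfloor Nx\rfloor)-\rho_0(x)\big|\dd x\to0 .
\]
This implies the first claim. Together with \eqref{blocks} it implies the second.
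\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Fix $0<t'<t$ and $n$. Since $H(g_t)$ is non-increasing, we can bound $H(g_{tN/\eps})$ by the average of the right hand side of \eqref{blocks} over the macroscopic time interval $[t',t]$. By \eqref{dissip}, the term with $I$ is $o(N^d)$. To the next term we apply \eqref{le} with $h_n=s(\eta^n(0))$. As $n\to\infty$, we have $\bar h_n\to s$ uniformly on $[0,1]$. Hence
\[
\limsup_NN^{-d}H(g_{tN/\eps})\le\frac1{t-t'}\int_{t'}^t\!\int_{\T^d}s(\rho).
\]
Letting $t'\uparrow t$ gives the upper bound.

For $\varphi\in C(\T^d)$, the entropy inequality and \eqref{hl} give
\[
\liminf_NN^{-d}H(g_{tN/\eps})\ge\int_{\T^d}\Big(\varphi\,\rho(t,\cdot)-\log\frac{1+e^\varphi}2\Big).
\]
The supremum of the right hand side over $\varphi$ is $\int s(\rho(t,\cdot))$.
\end{proof}

\appendix

\section{A Feynman--Kac bound}\label{app:FK}

The following lemma is an $L^p$ version of the usual Feynman--Kac estimate, see \cite{KOV89}. Its consequence \eqref{sharp} is a dual form of the inequality between entropy, Fisher information and large deviation cost studied in \cite{HPST20}. We give the proof because we need the exact constant.

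\begin{lemma}\label{lem:FK}
Let $0<\vartheta<1$. Let $W_t$ be deterministic, bounded and measurable in $t$, with $W_t\preceq(1-\vartheta)I$. Let $\psi$ be a probability density. Then, for every $\tau>0$,
\[
\E\Big[g_0(\eta_0)^{-\vartheta}\,\psi(\eta_\tau)^\vartheta\exp\Big(\vartheta\int_0^\tau W_t(\eta_t)\dd t\Big)\Big]\le1 .
\]
\end{lemma}

\begin{proof}
Let $k_t\ge0$ solve $\partial_tk=L^*k+\vartheta W_tk$ with $k_0=g_0^{1-\vartheta}$, where the adjoint is taken in $L^2(\nu)$. In this proof let $p=1/(1-\vartheta)$. By the Feynman--Kac formula and H\"older's inequality, the expectation equals $\nu[k_\tau\psi^\vartheta]\le\nu[k_\tau^p]^{1/p}$.

The operator $A^*$ is a Markov generator that preserves $\nu$, so $\nu[k^{p-1}A^*k]\le0$. For $S$ we use the elementary inequality
\[
(a^{p-1}-b^{p-1})(a-b)\ge\frac{4(p-1)}{p^2}\big(a^{p/2}-b^{p/2}\big)^2,\qquad a,b\ge0,
\]
in which $(p-1)/p^2=\vartheta(1-\vartheta)$. With the density $g=k^p/\nu[k^p]$ we obtain
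\[
\frac1p\frac{\mathrm d}{\mathrm dt}\log\nu[k^p]\le\vartheta\big(\nu[gW_t]-(1-\vartheta)I(g)\big)\le0 .
\]
Since $\nu[k_0^p]=1$, the lemma follows.
\end{proof}

\section{Symbolic index}\label{app:index}

\begin{center}
\begin{tabular}{lll}
\toprule
Object & Meaning & Section\\
\midrule
$\bar h$ & Bernoulli mean of a local function & 1\\
$H$, $s$ & Microscopic and macroscopic entropy & 1\\
$I$, $I_B$, $\preceq$ & Dirichlet forms and the associated order & \ref{sec:setup}\\
$[u]_B$, $m_B$, $\hat u$ & Average, particle density, projection on $[0,1]$ & \ref{sec:setup}\\
$z$, $\fr$ & Deviation $\eta-u$ and flux remainder & \ref{sec:small}\\
$V$, $K$ & Truncated gradient and feedback matrix & \ref{sec:small}\\
$\cD$, $\cR$, $\fl$ & Static error terms and logarithmic loss & \ref{sec:small}\\
$\sigma$, $w$, $\delta_\gamma$ & Regularised entropy, $\sigma'(u)$, regularisation error & \ref{sec:entropy}\\
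$\theta$, $\kappa$ & $\eps^{1/24}$ and $\theta^4$ & \ref{sec:entropy}\\
$\sG$, $\sE$, $\sM$ & Feedback, dissipation, and $N^d+\sG+\sE$ & \ref{sec:entropy}\\
$\sH$ & Entropy relative to the decoupled law & \ref{sec:entropy}\\
$\fe$, $\fq$, $\fp$ & Corrected entropy, its flux and its production & \ref{sec:entropy}\\
\bottomrule
\end{tabular}
\end{center}

\begin{thebibliography}{BGRS06}

\bibitem[AOT14]{AOT14} A. Azouani, E. Olson and E. S. Titi. Continuous data assimilation using general interpolant observables. \emph{J. Nonlinear Sci.} 24, 2014.

\bibitem[BFG13]{BFG13} L. Bertini, A. Faggionato and D. Gabrielli. Large deviation principles for nongradient weakly asymmetric stochastic lattice gases. \emph{Ann. Appl. Probab.} 23, 2013.

\bibitem[BGRS06]{BGRS06} C. Bahadoran, H. Guiol, K. Ravishankar and E. Saada. Euler hydrodynamics of one-dimensional attractive particle systems. \emph{Ann. Probab.} 34, 2006.

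\bibitem[DiP85]{DiP85} R. J. DiPerna. Measure-valued solutions to conservation laws. \emph{Arch. Rational Mech. Anal.} 88, 1985.

\bibitem[EGH00]{EGH00} R. Eymard, T. Gallou\"et and R. Herbin. Finite volume methods. In \emph{Handbook of Numerical Analysis VII}, North-Holland, 2000.

\bibitem[EMY94]{EMY94} R. Esposito, R. Marra and H.-T. Yau. Diffusive limit of asymmetric simple exclusion. \emph{Rev. Math. Phys.} 6, 1994.

\bibitem[FN06]{FN06} J. Fritz and K. Nagy. On uniqueness of the Euler limit of one-component lattice gas models. \emph{ALEA} 1:367--392, 2006.

\bibitem[Fri04]{Fri04} J. Fritz. Entropy pairs and compensated compactness for weakly asymmetric systems. \emph{Adv. Stud. Pure Math.} 39:143--171, 2004.

\bibitem[FT04]{FT04} J. Fritz and B. T\'oth. Derivation of the Leroux system as the hydrodynamic limit of a two-component lattice gas. \emph{Comm. Math. Phys.} 249, 2004.

\bibitem[GJ14]{GJ14} P. Gon\c{c}alves and M. Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. \emph{Arch. Ration. Mech. Anal.} 212, 2014.

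\bibitem[Hoe63]{Hoe63} W. Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.} 58, 1963.

\bibitem[HPST20]{HPST20} B. Hilder, M. A. Peletier, U. Sharma and O. Tse. An inequality connecting entropy distance, Fisher information and large deviations. \emph{Stochastic Process. Appl.} 130, 2020.

\bibitem[JM18]{JM18} M. Jara and O. Menezes. Non-equilibrium fluctuations of interacting particle systems. arXiv:1810.09526.

\bibitem[KOV89]{KOV89} C. Kipnis, S. Olla and S. R. S. Varadhan. Hydrodynamics and large deviation for simple exclusion processes. \emph{Comm. Pure Appl. Math.} 42, 1989.

\bibitem[Kru70]{Kru70} S. N. Kruzhkov. First order quasilinear equations in several independent variables. \emph{Math. USSR-Sb.} 10, 1970.

\bibitem[Leg11]{Leg11} N. Leger. $L^2$ stability estimates for shock solutions of scalar conservation laws using the relative entropy method. \emph{Arch. Ration. Mech. Anal.} 199, 2011.

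\bibitem[LQSY04]{LQSY04} C. Landim, J. Quastel, M. Salmhofer and H.-T. Yau. Superdiffusivity of asymmetric exclusion process in dimensions one and two. \emph{Comm. Math. Phys.} 244, 2004.

\bibitem[LS13]{LS13} D. Lundholm and J. P. Solovej. Hardy and Lieb--Thirring inequalities for anyons. \emph{Comm. Math. Phys.} 322, 2013.

\bibitem[LY98]{LY98} T.-Y. Lee and H.-T. Yau. Logarithmic Sobolev inequality for some models of random walks. \emph{Ann. Probab.} 26:1855--1873, 1998.

\bibitem[QY98]{QY98} J. Quastel and H.-T. Yau. Lattice gases, large deviations, and the incompressible Navier--Stokes equations. \emph{Ann. of Math.} 148, 1998.

\bibitem[Rez91]{Rez91} F. Rezakhanlou. Hydrodynamic limit for attractive particle systems on $\Z^d$. \emph{Comm. Math. Phys.} 140, 1991.

\bibitem[Set26]{Set26} S. Sethuraman. Notes on hydrodynamic limits and related topics. arXiv:2608.20252.

\bibitem[SU10]{SU10} T. Sagawa and M. Ueda. Generalized Jarzynski equality under nonequilibrium feedback control. \emph{Phys. Rev. Lett.} 104, 2010.

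\bibitem[SV79]{SV79} D. W. Stroock and S. R. S. Varadhan. \emph{Multidimensional Diffusion Processes}. Springer, 1979.

\bibitem[Yau91]{Yau91} H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg--Landau models. \emph{Lett. Math. Phys.} 22, 1991.

\bibitem[Yau97]{Yau97} H.-T. Yau. Logarithmic Sobolev inequality for generalized simple exclusion processes. \emph{Probab. Theory Related Fields} 109:507--538, 1997.

\end{thebibliography}

\end{document}
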